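# A positive rule for Schubert times Schur for all shapes not containing (4,3,2,1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive combinatorial rule for multiplying an arbitrary Schubert polynomial by a Schur polynomial $s_\lambda(x_1,\dots,x_k)$, for every $k$ and every $\lambda\not\supseteq(4,3,2,1)$. This includes all shapes with three rows or three columns. For $k\le 4$ we obtain a rule for every $\lambda$. The rule reduces planar point–line incidence graphs by local moves.

## 1. Introduction

Fix $1\le k<n$ and $v,w\in S_n$, and put $d=\ell(w)-\ell(v)$. For $\lambda\vdash d$, let $c_\lambda=c_\lambda(v,w,k)$ be the coefficient of $\mathfrak S_w$ in $s_\lambda(x_1,\dots,x_k)\,\mathfrak S_v$.

### Previous results

One family of positive rules restricts the permutations. Lenart [Le] gave a growth diagram rule when $v$ has no descent before $k$ or no descent after $k$, a case first solved by Kogan [Ko]. This was extended to separated descents by Huang [H], Huang–Pylyavskyy [HP] and Knutson–Zinn-Justin [KZ]. The almost separated descent rule of [KZ] allows $v$ to have at most one descent before $k$, or at most one after $k$. Beligan [Be] and Knutson [Kn] treat special classes of pairs $(v,w)$.

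A second family allows arbitrary $v,w$ and restricts $\lambda$. Sottile [So] treated hooks. Mészáros–Panova–Postnikov [MPP] proved a nonnegative expansion for a hook plus a box. Yu [Yu] recently solved the case of two rows, and hence of two columns. Hooks, two-row shapes and two-column shapes are exactly the shapes not containing $(3,2,1)$.

Results for all shapes were announced in the preprints [ABS, AB]. We do not use them, and the later paper [Yu] treats even the two-row case as previously open.

### New results

**Theorem 1.** Let $v,w,k$ be arbitrary and let $\lambda\not\supseteq(4,3,2,1)$. Then $c_\lambda$ is given by the positive rule of Theorem A or Theorem B below, applied to $(v,w,k,\lambda)$ or to $(w_0vw_0,w_0ww_0,n-k,\lambda')$.

These are the shapes that can be covered by a total of three rows and columns. They include all the shapes in the second family above, and all shapes with at most nine boxes.

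**Corollary 2.** There is a positive rule for $c_\lambda$, for every $\lambda$, whenever $v$ and $w$ differ in at most four of the first $k$ positions, or in at most four of the last $n-k$ positions. In particular, this covers every product $s_\lambda(x_1,\dots,x_k)\mathfrak S_v$ with $k\le4$.

Thus we remove the descent hypothesis of [Le] for the shapes in Theorem 1, and for all shapes when $k\le 4$. Our rule does not use growth diagrams. We do not settle Lenart's conjecture about them, or the case of arbitrary $\lambda$ and $k$.

Several ideas are borrowed. Our first graph is a projected vector–relation configuration [AGPR], and is a planar analogue of the parallel classes in [Yu]. The second is inspired by T-graphs [KS] and T-duality [LPW]. The firing moves are modelled on the degenerations in [Va, Kn]. The square move and the use of Euler's formula are modelled on [Ku], although our webs differ from Kuperberg's.

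## 2. From $(v,w)$ to a diagram

Write $w=w'y$, where $y\in S_k\times S_{n-k}$ and $w'$ has no descent outside $k$. Using divided differences,
$$c_\lambda=\partial_w(s_\lambda\mathfrak S_v)=\partial_{w'}(s_\lambda\,\partial_y\mathfrak S_v).$$
So all $c_\lambda$ vanish unless $\ell(vy^{-1})=\ell(v)-\ell(y)$, and in that case we may replace $(v,w)$ by $(vy^{-1},w')$. They also vanish unless $v\le w$. **From now on, $w$ is $k$-Grassmannian and $v\le w$.**

Take the Young diagram $(w(k)-k,\dots,w(1)-1)$. Give the box in row $r$ and column $c$ the *index* $i=k+c-r$. Read the boxes row by row from the top, and from left to right in each row. Start with $y=v$. At a box of index $i$, if $ys_i<y$, write $0$ and replace $y$ by $ys_i$. Otherwise write $+$.

Call the resulting filling $D$. Let $\rho$ and $\chi$ be the numbers of its rows and columns, respectively, that contain a $+$.

Let $R=\overline{B_-vB/B}\cap\overline{BwB/B}$ be the Richardson variety. Let $V$ be the tautological rank $k$ bundle on it, with Chern roots $-x_1,\dots,-x_k$. Then
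$$c_\lambda=\int_R s_\lambda(x_1,\dots,x_k).$$
We use two known facts.

* No $0$ of $D$ has both a $+$ to its left in its row and a $+$ above it in its column [Po, Theorem 19.1], [LW, Theorem 5.1].
* Start with the identity matrix $g$ and read $D$. At a $0$ of index $i$, exchange rows $i$ and $i+1$ of $g$, changing the sign of the new row $i$. At a $+$, add $t$ times row $i$ to row $i+1$, with a new parameter $t\in\mathbb C^*$. The map $(\mathbb C^*)^d\to R$, $t\mapsto gB$, is an open embedding [MR, Lemma 3.5 and Proposition 5.2].

During this process, let $\mathbf r_1,\dots,\mathbf r_n\in\mathbb C^k$ be the rows of the matrix formed by the first $k$ columns of $g$. We call $1,\dots,n$ *slots*. Initially, slots $1,\dots,k$ are *fresh* and the others are *empty*. A $0$ exchanges slots $i$ and $i+1$, together with their types. A $+$ makes both slots *active*.

**Lemma 3.** Just before a box of index $i$ is read, the following hold.

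1. Slot $i$ is active if there is a $+$ to the left of the box, and is fresh otherwise. Slot $i+1$ is active if there is a $+$ above the box, and is empty otherwise.
2. We have $\mathbf r_j=0$ exactly when slot $j$ is empty, and $\mathbf r_i\notin\mathbb C\mathbf r_{i+1}$.

*Proof.* Let the box be $(r,c)$. Slot $i$ was last touched by the box $(r,c-1)$, or is untouched if $c=1$. Slot $i+1$ was last touched by $(r-1,c)$, or is untouched if $r=1$. This gives (1) by induction. By induction along row $r$, coordinate $k+1-r$ is nonzero in $\mathbf r_i$ and zero in $\mathbf r_j$ for all $j>i$. This gives (2). ∎

In particular, at every $0$, slot $i$ is fresh or slot $i+1$ is empty. At the end there are $k-\rho$ fresh slots, $n-k-\chi$ empty slots and $\rho+\chi$ active slots.

## 3. Webs

All graphs are bipartite and may have multiple edges. Their vertices are called *points* and *lines*. The length of a face is the length of its boundary walk. The boundary walk of the outer face is the *outer walk*.

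A **web** is a graph with $a(u)\ge0$ *chips* on each vertex $u$, and with a plane embedding of each component, such that in each component:

* **(W1)** every *loaded* vertex, meaning one with $a(u)>0$, lies on the outer face;
* **(W2)** every bounded face has length at least $6$.

A web is *reduced* if every unloaded vertex has degree at least $3$. A connected plane graph is *taut* if it satisfies (W2) and all its vertices of degree at most $2$ lie on the outer face. The components of a reduced web are taut.

We often delete a vertex $u$ lying on the outer face. The bounded faces of the resulting components are then old faces. The neighbours of $u$, and the other old outer vertices, lie on the outer faces of their components. So this operation preserves (W1), (W2) and tautness.

**Lemma 4.** A connected plane graph satisfying (W2), with outer walk of length $b$, satisfies
$$\sum_u(3-\deg u)\ge b/2+3. \tag{1}$$
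A taut graph has no cycle of length $2$ or $4$. If it has an edge, then it has a leaf or two consecutive vertices of degree $2$ on its outer walk.

*Proof.* Suppose there are $N$ vertices, $I$ edges and $f$ bounded faces. Then $N-I+f=1$ and $2I\ge6f+b$, which give (1).

Given a cycle of length $b\le4$ in a taut graph, apply (1) to the subgraph on and inside the cycle. The left side is at most $b$, a contradiction.

Finally, if there is no leaf, (1) gives more than $b/2$ vertices of degree $2$. All of them lie on the outer walk, so two are consecutive. ∎

### Evaluation

Let $z_1,z_2,z_3$ be variables. Put $e_3=z_1z_2z_3$ and $\Delta_j=\prod_{i\ne j}(z_j-z_i)$. A *colouring* is any map $\kappa$ from the vertices to $\{1,2,3\}$. For a point $p$ and a line $L$, put
$$\eta_p=z_{\kappa(p)},\qquad \omega_p=e_3/\eta_p,\qquad \xi_L=z_{\kappa(L)},\qquad [pL]=\xi_L-\eta_p .$$
Define
$$\Phi(G)=\sum_\kappa\frac{\prod_{\text{edges }pL}[pL]}{\prod_u\Delta_{\kappa(u)}}\ \prod_p\omega_p^{a(p)}\prod_L\xi_L^{a(L)} .$$

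A **marked web** is a web whose points are all unloaded, together with $m(L)\ge0$ *marks* on each line, such that every marked line is loaded. Put $\tau=-z_3$ and $\sigma_L=\xi_L+\tau$. For a marked web, define
$$\Psi(G)=\sum_\kappa\frac{\prod_{\text{edges }pL}[pL]}{\prod_u\Delta_{\kappa(u)}}\ \prod_L\sigma_L^{a(L)}\xi_L^{m(L)} .$$
Both evaluations are multiplicative over components.

We have $\sum_jz_j^r/\Delta_j=h_{r-2}(z_1,z_2,z_3)$ for $r\ge0$, where $h_{-1}=h_{-2}=0$. Also $\omega_p=e_2-e_1\eta_p+\eta_p^2$. So both evaluations are polynomials, and they have the following properties.

* They vanish if some unloaded vertex has degree at most $1$.
* They are unchanged by deleting an unloaded vertex of degree $2$.
* They vanish if some component has no chips. Indeed, that component's value is homogeneous of degree $I-2N$, which is negative by (1).

For two vertices of the same type, let $\langle u,u'\rangle$ be $\Delta_{\kappa(u)}$ if their colours agree, and $0$ otherwise. Inserting this factor in an evaluation identifies $u$ with $u'$.

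**Lemma 5.** The following identities hold for all colourings:
$$\omega_p\xi_L=e_3+[pL]\,\omega_p, \tag{2}$$
$$\xi_L\xi_{L'}=\sum_{\kappa(p)=1}^3[pL][pL']\,\omega_p/\Delta_{\kappa(p)}, \tag{3}$$
$$[pL][p'L]\,\omega_p\omega_{p'}=e_3\,[pL][p'L]\,\xi_L+\langle p,p'\rangle[pL]\,\omega_p\xi_L, \tag{4}$$
$$[pL][pL'][p'L][p'L']=\langle p,p'\rangle[pL][pL']+\langle L,L'\rangle[pL][p'L]. \tag{5}$$

*Proof.* Identity (2) is immediate, and (3) is Lagrange interpolation evaluated at $0$.

In (4), every term vanishes if $L$ has the colour of $p$ or $p'$. If the three colours are distinct, then $\omega_p\omega_{p'}=e_3\xi_L$. Otherwise $\eta_p=\eta_{p'}=\eta\ne\xi_L$. Let $\zeta$ be the third variable. The left side minus the first term on the right is $(\xi_L-\eta)^2\xi_L^2\zeta(\zeta-\eta)$, which is the second term.

In (5), suppose first that neither pair $p,p'$ nor $L,L'$ has equal colours. Then some point has the colour of some line, and both sides vanish. If exactly one pair has equal colours, say $p,p'$, then $[pL][pL']$ is $0$ or $\langle p,p'\rangle$. If both pairs do, then either $[pL]=0$ or $\langle p,p'\rangle+\langle L,L'\rangle=[pL]^2$. In each case (5) follows. ∎

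## 4. Two reduction algorithms

Each algorithm builds a tree by replacing a web with at most two *children*. Whenever there is a choice, use any fixed convention. When vertices are identified, their chips and marks are added.

Both algorithms use the following move whenever the web is not reduced.

**Trim.** Choose an unloaded vertex $u$ of degree at most $2$. If $\deg u=2$ and every component of $G-u$ has a chip, the only child is $G-u$. Otherwise there is no child.

This preserves both evaluations, by Section 3. To see that the child is a web, consider the two sides of $u$. If they are different faces, these merge into the outer face or into a face of length at least $8$. If they are the same face, then $u$ is a cut vertex. That face must be the outer one, since otherwise one component of $G-u$ would be enclosed and would have no chips.

### Algorithm A, for webs

We need two auxiliary operations.

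**Square.** Given a face of length $4$ with four distinct vertices, form two graphs. In one, identify the two points across the face. In the other, identify the two lines. In each case the four sides of the face become two edges. All other faces keep their lengths.

**P$(p,L,p')$.** Here $p,L,p'$ are consecutive on the outer walk, $p\ne p'$ are loaded, and either $p$ is a leaf or $L$ has degree $2$. There are two results.

1. Remove one chip from each of $p$ and $p'$, and add one to $L$. Record a factor $e_3$.
2. Identify $p$ with $p'$ and the edge $pL$ with $p'L$. Move one chip from the resulting point to $L$.

To draw the second result, erase $p$ if it is a leaf. Otherwise contract the path $pLp'$ and reattach $L$ as a leaf in the outer face.

**Fire.** Suppose the web is reduced and has a component $C$ with at least three vertices. Write its outer walk as $\dots,u_{-1},u_0,u_1,\dots$. If $C$ has a leaf, let $u_0$ be a leaf. Otherwise, use Lemma 4 to choose the starting place and direction so that $u_{-1}$ is a point and $u_0$ is a line, both of degree $2$.

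* **(F0)** If $C$ has no leaf and $u_1$ is loaded, apply P$(u_{-1},u_0,u_1)$.

In all other cases, let $r\ge2$ be least such that $u_r$ is loaded. Draw an arc in the outer face from $u_0$ to $u_r$, so that it bounds a new bounded region together with $u_0,\dots,u_r$.

* **(F1)** Suppose $u_0,u_r$ are a point $p$ and a line $L$, in either order. There are two results. In the first, remove a chip from each and record a factor $e_3$. In the second, remove a chip from $L$ and add the arc as an edge.
* **(F2)** Suppose both are lines. Remove a chip from each. Join them along the arc through a new point carrying one chip.
* **(F3)** Suppose both are points, so that $u_0$ is a leaf. If $r=2$, apply P$(u_0,u_1,u_2)$. Otherwise join them along the arc through a new unloaded line $L$, and apply P$(u_0,L,u_r)$.

Finally, apply Square to any result with a bounded face of length $4$. The graphs so obtained are the children.

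A reduced web is *terminal* if each component has at most two vertices. Discard it if some component is an isolated line with one chip. Otherwise, assign a partition to each component as follows.

| Component | Partition |
|---|---|
| a point with $a$ chips | $(a-1,a-1)$ |
| a line with $b$ chips | $(b-2)$ |
| an edge, with $a$ chips on its point and $b$ on its line | $(a+b-2,a-1)$ |

For a remaining terminal node $T$, let $\operatorname{sh}(T)$ be the skew shape formed by placing corner to corner these partitions and one column $(1,1,1)$ for each factor $e_3$ recorded on the way to $T$.

**Proposition 6.** Algorithm A is well defined and terminates, and
$$\Phi(G)=\sum_T s_{\operatorname{sh}(T)}(z_1,z_2,z_3).$$

*Proof.* Recall that $C$ is simple by Lemma 4, and that its vertices of degree at most $2$ are loaded.

*The ends of the arc are distinct.* Suppose $u_r=u_0$. Since $u_1$ is not a leaf, $r>2$, so $u_{r-1}$ is an unloaded neighbour of $u_0$. The only possibility is $u_{r-1}=u_1$. Thus $u_0u_1$ is a bridge. The part of $C$ beyond it, together with $u_0$, has outer walk $u_0,\dots,u_r$. Every vertex of this part other than $u_0$ is unloaded, and so has degree at least $3$. This contradicts (1).

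*The results satisfy (W1).* The arc hides only the visits $u_1,\dots,u_{r-1}$. Among them only $u_1$ can be loaded, and only when $u_0$ is a leaf. In that case the same vertex is also visited as $u_{-1}$, and this visit is not hidden. Operation P keeps all its vertices on the outer face. Square removes no vertex from the outer face.

*The children satisfy (W2).* The new face has length $r+1\ge4$ in (F1), length $r+2\ge4$ in (F2), and length $r+2\ge6$ when a line is added in (F3). The second result of P shortens at most one bounded face, by $2$. So at most one result has a short face, and it has just one, of length $4$.

The four vertices of that face are distinct. Indeed, in a simple graph, two vertices two steps apart on a face walk differ unless the vertex between them is a leaf. None of $u_1,\dots,u_{r-1}$ is a leaf, and no leaf of $C$ lies on a bounded face. So Square applies, and its results are webs.

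*The value is preserved.* Moves (F1), (F2), P and Square are the identities (2), (3), (4) and (5). Adding an unloaded line of degree $2$ does not change $\Phi$.

*The algorithm terminates.* Fire decreases $3\sum_pa(p)+2\sum_La(L)$ and adds at most one vertex. Trim preserves this sum and removes a vertex.

Finally, the bialternant formula shows that each component in the table evaluates to the corresponding Schur polynomial. For example, an edge gives
$$\sum_{\pi\in S_3}\pi\left(\frac{z_1^{a+b}z_2^a}{(z_1-z_2)(z_1-z_3)(z_2-z_3)}\right)=s_{(a+b-2,a-1)}.$$
An isolated line with one chip gives $0$. ∎

### Algorithm B, for marked webs

**Sweep.** Suppose the marked web is reduced and has an edge. Choose consecutive vertices $L,q,L'$ on an outer walk such that $L\ne L'$ are loaded lines. There are two children.

1. Delete $q$, and add one chip to each of its neighbours other than $L$ and $L'$.
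2. Identify $L$ with $L'$, and $qL$ with $qL'$, across the outer face. Remove one chip from the resulting line.

A reduced marked web with no edges is *terminal*.

**Proposition 7.** Algorithm B is well defined and terminates, and
$$\Psi(G)=\sum_{T\text{ terminal}}\ \prod_{L\in T}\ \sum_{j\ge0}\binom{a(L)-1}{j}\tau^j\,h_{a(L)+m(L)-2-j}(z_1,z_2). \tag{6}$$

*Proof.* In a reduced component with an edge, only loaded lines contribute positively to (1), and each contributes at most $2$. So there are more than $b/4$ loaded lines. The outer walk makes $b/2$ visits to lines, so two consecutive ones are loaded. They are distinct, because the graph is simple and $\deg q\ge3$. Thus Sweep can be applied.

The first child is a marked web because $q$ lies on the outer face. In the second, the bounded faces keep their lengths, and the merged line is loaded and lies on the outer face.

Apply (5) to $q$ and an auxiliary point $o$ of colour $3$:
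$$[qL][qL']\sigma_L\sigma_{L'}=\langle q,o\rangle\sigma_L\sigma_{L'}+\langle L,L'\rangle[qL]\sigma_L .$$
The first term forces $\kappa(q)=3$, which turns every other edge factor $[qM]$ into $\sigma_M$. So the two terms give the two children.

Every move removes a vertex, so the algorithm terminates. An isolated line with $a\ge1$ chips and $m$ marks has value
$$\frac{z_1^m(z_1+\tau)^{a-1}-z_2^m(z_2+\tau)^{a-1}}{z_1-z_2},$$
which is the factor in (6). ∎

## 5. The rules

### Shapes with at most three rows

We build a graph in which each nonempty slot *refers to* a point. Start with $k$ isolated points, one for each fresh slot, and read $D$. At a $0$, exchange the two slots. At a $+$ of index $i$, let $p$ be the point of slot $i$.

* If slot $i+1$ is empty, let it refer to $p$.
* Otherwise let $p'$ be its point. If $p$ and $p'$ have no common neighbour, create a line adjacent to both. Attach a new point $p''$ to their common neighbour, and let slot $i+1$ refer to $p''$ instead of $p'$.

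At the end, give each point one chip for each slot referring to it. Call the result $G(D)$. Lemma 10 below constructs an embedding that makes it a web.

**Theorem A.** If $\lambda$ has at most three rows, then $c_\lambda$ is the number of pairs consisting of

* a terminal node $T$, not discarded, of Algorithm A applied to $G(D)$, and
* a Littlewood–Richardson tableau of shape $\operatorname{sh}(T)$ and content $(\chi-\lambda_3,\chi-\lambda_2,\chi-\lambda_1)$.

### Shapes with $\lambda_3\le1$

We build a connected plane graph $H$, starting from a single point $o$. Its outer walk, read from $o$, makes one visit to a line for each active slot, in order. Let $L_i$ be the line visited for slot $i$. Let $y_j$ be the point visited after the active slots $\le j$ and before the active slots $>j$. Thus $y_0=y_n=o$.

At a $0$, exchange the two slots. At most one is active, so the graph and its walk are unchanged. At a $+$ of index $i$, do the following in the outer face.

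1. If slot $i$ is fresh, attach a new line $L_i$ as a leaf at the visit $y_{i-1}=y_i$.
2. Attach a new point $y'$ at the visit $L_i$.
3. If slot $i+1$ is empty, set $L_{i+1}=L_i$. Otherwise join $y'$ to $y_{i+1}$ through a new line, which becomes $L_{i+1}$. This encloses a face of length $6$.
4. Set $y_i=y'$.

In the final graph, call the points on the outer walk *boundary points*, and let $\beta$ be their number. For a line $L$, let $m(L)$ be the number of visits of the outer walk to $L$, and put
$$a(L)=\#\{\text{edges from $L$ to boundary points}\}-m(L).$$
Each visit leaves $L$ along a different edge, so $a(L)\ge0$. Call $L$ *exceptional* if $m(L)>0$ and $a(L)=0$. Let $\epsilon$ be the number of exceptional lines.

Let $W(D)$ be $H$ with its boundary points and exceptional lines deleted, with chips $a$ and marks $m$. It is a marked web, by the remark before Lemma 4. Put
$$\Omega=(z_1+\tau)(z_2+\tau)=\tau^2+\tau s_{(1)}+s_{(1,1)}$$
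and
$$\Theta=\Omega^{\rho+\chi-\beta-\epsilon}\ \Psi(W(D))\prod_{L\text{ exceptional}}\bigl(\tau h_{m(L)-1}+s_{(1,1)}h_{m(L)-2}\bigr). \tag{7}$$
The symmetric polynomials here are in $z_1,z_2$.

**Theorem B.** Let $\lambda_3\le1$.

1. Suppose no column of $D$ contains two $+$'s. Then $c_\lambda$ is the number of semistandard tableaux of shape $\lambda$ and content $\alpha$, where $\alpha_r$ is the number of $+$'s in row $r$.
2. Otherwise $\rho+\chi-\beta-\epsilon\ge0$ and $c_{(d)}=0$. For $\lambda_2\ge1$, the number $c_\lambda$ is the coefficient of
$$\tau^{\rho-\ell(\lambda)}\,s_{(\chi-\lambda_2,\,\chi-\lambda_1)}(z_1,z_2)$$
in $\Theta$.

Part (2) is a counting rule. Choose a terminal node of Algorithm B. Then choose one term from each factor of (6) and (7), treating a binomial coefficient as a choice of subset, so that the total power of $\tau$ is $\rho-\ell(\lambda)$. Finally, choose a Littlewood–Richardson tableau of content $(\chi-\lambda_2,\chi-\lambda_1)$ for the resulting product of Schur polynomials.

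In both rules every branch has $O(n^2)$ steps. So the objects being counted can be verified in time polynomial in $n$.

**Example.** Let $k=4$, $v=132546$ and $w=245613$. The rows of $D$ are $0{+}$, ${+}{+}$, $0{+}$ and ${+}$. So $\rho=4$ and $\chi=2$.

The web $G(D)$ has three lines through one unloaded point. Each line has two leaves, with one chip each. Algorithm A gives $\Phi=2s_{(1)}$, so $c_{(2,2,1)}=2$.

The graph $H$ is a polygon with six points and six lines, together with an inner line through three alternate points. So $W(D)$ consists of six isolated lines with $(a,m)=(1,1)$ and one with $(a,m)=(3,0)$. Hence $\Theta=s_{(1)}+2\tau$. This gives $c_{(2,1,1,1)}=1$ and again $c_{(2,2,1)}=2$. These values agree with the transpose of the example in the introduction of [Yu].

## 6. Incidence varieties

Let $\mathbb T=(\mathbb C^*)^3$ act on $E=\mathbb C^3$ with weights $z_1,z_2,z_3$. Let $G$ be a graph with $N$ vertices and $I$ edges. Let $Y_G$ be the scheme of assignments of points and lines of $\mathbb P(E)$ to the vertices of $G$, such that adjacent vertices are incident. It is cut out by $I$ equations in a product of $N$ projective planes.

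Put $\delta(G)=2N-I$. Call $G$ *sound* if $Y_G$ is irreducible, generically reduced and of dimension $\delta(G)$.

The fixed points of the product correspond to colourings. Colour $j$ means the $j$th coordinate point, or the coordinate line missing that point. In both cases the tangent Euler class is $\Delta_j$. The classes $\eta_p$, $\omega_p$ and $\xi_L$ are the Euler classes of $p$, $E/p$ and $E/L$. An incidence equation has class $[pL]$. So, for a sound web with chips only on points, localization gives
$$\Phi(G)=\int_{Y_G}\prod_p\omega_p^{a(p)}. \tag{8}$$

An *ear* is a path $q,L,p,M$ whose middle vertices $L$ and $p$ are new.

**Lemma 8.** Soundness is preserved by adding an isolated vertex or a leaf. It is also preserved by adding an ear $q,L,p,M$, provided that $q\notin M$ in a general configuration.

*Proof.* Consider the map that forgets the new vertices. In the first two cases it is a projective bundle. For an ear, it is a $\mathbb P^1$-bundle where $q\notin M$, and elsewhere its fibre is a union of two projective lines. So all fibres have dimension $1$.

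Every component of the new scheme has dimension at least the new value of $\delta$, which is one more than the old value. Hence every component dominates the old scheme, and the claim follows. ∎

Let $Y_G^\circ\subseteq Y_G$ be the open set where distinct vertices receive distinct points or lines.

**Lemma 9.** Let $G$ be a web with chips only on points, with no cycle of length $2$ or $4$, and with $Y_G^\circ\ne\emptyset$. Then $Y_G^\circ$ is irreducible of dimension $\delta(G)$, and
$$\Phi(G)=\int_{\overline{Y_G^\circ}}\prod_p\omega_p^{a(p)} .$$

*Proof.* The hypotheses are preserved by deleting vertices. By (1), there is a vertex $u$ of degree at most $2$. For any such vertex, $Y_G^\circ$ is open in a $\mathbb P^{2-\deg u}$-bundle over $Y_{G-u}^\circ$. This proves the first claim by induction.

Suppose such a vertex $u$ is unloaded. If $\deg u\le1$, the integrand is pulled back from a variety of smaller dimension, so both sides vanish. If $\deg u=2$, forgetting $u$ is birational, so deleting $u$ changes neither side. We may therefore assume that $G$ is reduced.

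By (8), it now suffices to prove the following statement: a graph with taut components is sound, and its general configuration has no coincidences and no incidences other than its edges.

We use induction. By Lemma 4, the graph is obtained from a smaller such graph by adding an isolated vertex, a leaf or an ear $q,L,p,M$. In the last case $q$ and $M$ are not adjacent, since there is no $4$-cycle. So they are generically not incident, and Lemma 8 applies.

The new vertices create no coincidence or extra incidence. This is clear for an isolated vertex or a leaf. For an ear, it holds because $p$ is a general point of $M$ and $L$ is a general line through $q$. ∎

Both remaining proofs use the following fact. Suppose two irreducible $\mathbb T$-varieties map properly and equivariantly to a representation $U$, and are birational over $U$. Then their fundamental classes have the same pushforward to $H^*_{\mathbb T}(U)=\mathbb Z[z_1,z_2,z_3]$.

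## 7. Proof of Theorem A

Take general parameters $t$. Assign to each point $p$ of $G(D)$ the vector $\mathbf r_p$ that was in its slot when $p$ was created. At every stage, $\mathbf r_j$ is proportional to the vector of the point of slot $j$. In particular, $p\ne p'$ in the construction, by Lemma 3. The vectors of the neighbours of a line span a two-dimensional subspace.

**Lemma 10.** The graph $G(D)$ is a web with no cycle of length $2$ or $4$. Its vertices receive distinct subspaces of $\mathbb C^k$.

*Proof.* A line is created only between points with no common neighbour, and a new point is a leaf. So there are no cycles of length $2$ or $4$.

Each new point is a general point of the projective line through $\mathbf r_p$ and $\mathbf r_{p'}$. If it is collinear with two old points, both must lie on that line. By induction, the points are distinct, and three of them are collinear only if they have a common neighbour. It follows that the lines are distinct too.

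We draw the graph in the upper half-plane, with the slots in order on the axis. Each nonempty slot is joined to its point by a *leg*. We show inductively that this can be done without crossings.

At a $0$, one of the two slots is empty, or refers to an isolated point with a single leg. So the exchange can be drawn. At a $+$, a new leg to $p$, or a new line and the point $p''$, can be drawn alongside the legs of slots $i$ and $i+1$.

The remaining case is that $p$ and $p'$ already have a common neighbour $L$. The path $pLp'$, the two legs and the axis bound a disc. Let $S$ be the set of vertices strictly inside it. No point of $S$ has a leg.

Each noninitial point comes with a linear relation expressing its vector in terms of two earlier points on the same line. A function on the points that satisfies all these relations is the restriction of a linear form on $\mathbb C^k$.

Let $\phi$ be a linear form vanishing on $\mathbf r_p$ and $\mathbf r_{p'}$. Define $\phi'(q)=\phi(\mathbf r_q)$ for $q\in S$, and $\phi'(q)=0$ otherwise. On the neighbours of a line in $S$, this function agrees with $\phi$. On the neighbours of any other line, including $L$, it vanishes. So $\phi'$ satisfies all the relations and is a linear form. It vanishes on $\mathbf r_1,\dots,\mathbf r_n$, which span $\mathbb C^k$. Hence $\phi'=0$.

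Thus every point of $S$ is collinear with $p$ and $p'$, and so is adjacent to $L$. A line in $S$ would then give a $4$-cycle. So $S$ consists of leaves of $L$. We can therefore draw $p''$ and its leg inside the disc, and erase the old leg of slot $i+1$.

In the final drawing, the legs give (W1), and the absence of short cycles gives (W2). ∎

Let $\mathcal E$ be the total space of $V\otimes E$ over $R$. It maps properly to $E^n$. By the Cauchy identity, the pushforward of its class is
$$\int_R\frac{e_3^{\,n}}{\prod_{i\le k}\prod_{j\le3}(z_j-x_i)}=e_3^{\,n-k}\sum_\lambda c_\lambda\, s_\lambda(z_1^{-1},z_2^{-1},z_3^{-1}). \tag{9}$$
A dense open subset of $\mathcal E$ is parametrized by pairs $(t,A)$, where $A:\mathbb C^k\to E$ is linear. The map to $E^n$ is given by $\mathbf f_j=A\mathbf r_j$.

For general $A$, the subspaces in Lemma 10 have distinct images of the same dimensions. They give a point of $Y_G^\circ$, where $G=G(D)$. So Lemma 9 applies.

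Let $\mathcal Z$ be the variety of configurations in $\overline{Y_G^\circ}$ together with vectors $\mathbf f_1,\dots,\mathbf f_n$, where $\mathbf f_j$ lies in the point of slot $j$, or is zero if that slot is empty. By Lemma 9, the pushforward of $[\mathcal Z]$ to $E^n$ is
$$e_3^{\,n-k-\chi}\,\Phi(G). \tag{10}$$

We claim that the rational map from the pairs $(t,A)$ to $\mathcal Z$ is birational at every stage of the construction. This is clear initially, and a $0$ does not affect it. A $+$ increases both dimensions by one, since it adds either a nonempty slot or $1$ to $\delta(G)$.

The map also remains generically injective. If slot $i+1$ was empty, the new parameter is the ratio of $\mathbf f_{i+1}$ to $\mathbf f_i$. Otherwise, decomposing the new $\mathbf f_{i+1}$ in $p\oplus p'$ recovers both the parameter and the old $\mathbf f_{i+1}$. This proves the claim.

So (9) equals (10), which gives
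$$\Phi(G(D))=\sum_{\ell(\lambda)\le3}c_\lambda\,s_{(\chi-\lambda_3,\chi-\lambda_2,\chi-\lambda_1)}(z_1,z_2,z_3).$$
Schur Laurent polynomials are linearly independent. Theorem A now follows from Proposition 6 and the classical Littlewood–Richardson rule. ∎

## 8. Proof of Theorem B

In case (1), slot $i+1$ is empty at every $+$. So the first $k$ columns of $g$ have disjoint supports. Their spans give a birational parametrization of $\prod_r\mathbb P^{\alpha_r}$, on which $V$ is the sum of the tautological line bundles. Hence $c_\lambda$ is the coefficient of $x^\alpha$ in $s_\lambda$, as claimed.

From now on, assume that some column contains two $+$'s. Then $H$ has a bounded face, and so it has a cycle.

### The exponent is nonnegative

Let $L$ be an exceptional line. In the cyclic order around $L$, every edge to a boundary point is preceded by an outer corner, since $a(L)=0$. Every outer corner is in turn preceded by an edge to a boundary point. So all corners at $L$ are outer. Thus $L$ has exactly $m(L)$ edges, and they are bridges leading to boundary points.

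Let $M$ be the total number of these bridges. Deleting the exceptional lines leaves $1+M-\epsilon$ components. One contains a cycle, so at most $M-\epsilon$ are single points.

Every other boundary point has a nonexceptional neighbour. Start at an outer corner of such a point and rotate around it, crossing the bridges to exceptional lines. We find a visit to this point that is immediately followed by a visit to a nonexceptional line. There are $\rho+\chi-M$ visits to nonexceptional lines. Therefore
$$\beta\le(M-\epsilon)+(\rho+\chi-M)=\rho+\chi-\epsilon .$$

### A generating function

Let $E_2\subset E$ be the span of the first two basis vectors, and let $\mathbb C_\tau$ have weight $\tau$. Identify $\mathbb A=\mathbb P(E)\setminus\mathbb P(E_2)$ with $E_2\otimes\mathbb C_\tau$. Its origin is the third coordinate point, and its Euler class is $\Omega$.

Let $\mathcal E$ now be the total space of $(V\otimes E_2)\oplus(V^\perp\otimes\mathbb C_\tau)$ over $R$. It maps properly to $U=(E_2\oplus\mathbb C_\tau)^n$. The pushforward of its class, divided by the Euler class of $U$, is
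$$\frac{F}{(z_1z_2)^k\tau^{n-k}},\qquad\text{where}\quad F=\int_R\prod_{i=1}^k\frac{1+x_i/\tau}{(1-x_i/z_1)(1-x_i/z_2)} . \tag{11}$$

By the Cauchy identity for hook Schur functions,
$$F=\sum_\lambda c_\lambda\,s_\lambda(z_1^{-1},z_2^{-1}\mid\tau^{-1}).$$
These functions vanish if $\lambda_3\ge2$. If $\lambda_3\le1\le\lambda_2$, the Berele–Regev factorization [BR] gives
$$s_\lambda(z_1^{-1},z_2^{-1}\mid\tau^{-1})=\Omega\,\tau^{-\ell(\lambda)}\,s_{(\lambda_1,\lambda_2)}(z_1^{-1},z_2^{-1}). \tag{12}$$
For the remaining shape $(d)$, the value at $\tau=-z_1$ is $z_2^{-d}\ne0$.

It therefore suffices to prove
$$(z_1z_2)^\chi\tau^\rho F=\Omega\,\Theta. \tag{13}$$
Indeed, setting $\tau=-z_1$ then gives $c_{(d)}=0$, and (12) gives the other coefficients.

### A birational model

A dense open subset of $\mathcal E$ is parametrized by $t$, a linear map $A:\mathbb C^k\to E_2$, and a vector $\gamma^0\in0^k\oplus\mathbb C^{n-k}$. The image in $U$ is $(\mathbf f_j,\gamma_j)_j$, where $\mathbf f_j=A\mathbf r_j$ and $\gamma=(g^{-1})^{\mathsf T}\gamma^0$. A $+$ acts by
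$$\mathbf f_{i+1}\mapsto\mathbf f_{i+1}+t\mathbf f_i,\qquad \gamma_i\mapsto\gamma_i-t\gamma_{i+1}.$$
For general parameters, Lemma 3 shows that $\mathbf f_j=0$ exactly at empty slots, and $\gamma_j=0$ exactly at fresh slots.

Place $y_j$ at $\sum_{l\le j}\gamma_l\mathbf f_l\in\mathbb A$. For an active slot $j$, let $L_j$ be the line through $y_{j-1}$ and $y_j$, which has direction $\mathbf f_j$. A $+$ changes only the partial sum $y_i$, replacing it by
$$y'=y_i-t\gamma_{i+1}\mathbf f_i. \tag{14}$$
Keeping all earlier points and lines, we obtain a point of $Y_H$.

The graph $H$ is built from leaves and ears, and an ear joins $L_i$ to $y_{i+1}$. When it is added, $\mathbf f_i$ and $\mathbf f_{i+1}$ are independent by Lemma 3. Hence $y_{i+1}=y_i+\gamma_{i+1}\mathbf f_{i+1}$ does not lie on $L_i$. By Lemma 8, $H$ is sound.

Let $Y'\subset Y_H$ be the locus where all boundary points lie in $\mathbb A$ and $o$ is the origin. Translation identifies $\mathbb A\times Y'$ with an open subset of $Y_H$. So $Y'$ is irreducible and generically reduced, of dimension $\delta(H)-2$.

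Define $\mathcal Z\subset Y'\times U$ by the following conditions:

* $\gamma_j=0$ at fresh slots, and $\mathbf f_j=0$ at empty slots;
* $\mathbf f_j\in L_j\cap E_2$ and $\gamma_j\mathbf f_j=y_j-y_{j-1}$ at active slots.

Here $L_j\cap E_2$ is one-dimensional, because $L_j$ meets $\mathbb A$.

Over any point of $Y'$, an active slot contributes a plane curve of the form $xy=\text{constant}$. Over a general point the constant is nonzero, so the curve is smooth and irreducible. As in Lemma 8, $\mathcal Z$ is irreducible and generically reduced, with
$$\dim\mathcal Z=\delta(H)-2+\#\text{active}+\#\text{empty}+2\,\#\text{fresh}.$$
The map $\mathcal Z\to U$ is proper. Indeed, a point of $U$ determines the boundary points, and all other vertices range over projective planes.

The map from the parameters to $\mathcal Z$ is birational at every stage. This is clear initially, and a $0$ does not affect it. At a $+$, step 1 leaves the displayed dimension unchanged, and the remaining steps increase it by one. The old $y_i$ is still a vertex of $H$, so (14) recovers the new parameter, and hence the old data.

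Thus $\mathcal Z$ and $\mathcal E$ have the same pushforward to $U$.

### Localization

We embed $\mathcal Z$ in the total space of a vector bundle. The base has one factor for each vertex other than $o$:

* a copy of $\mathbb A$ for a boundary point;
* the dual plane with the line $E_2$ removed, for a line with $m(L)>0$;
* a projective plane for any other vertex.

The fibre has a summand $E_2$ for each fresh slot, $\mathbb C_\tau$ for each empty slot, and $(L_j\cap E_2)\oplus\mathbb C_\tau$ for each active slot.

In this smooth variety, $\mathcal Z$ is cut out in the expected codimension by the incidence equations, followed by one equation for each active slot. Its class is the product of their Euler classes. The fixed points are isolated and have nonzero tangent weights. They are the colourings in which boundary points have colour $3$ and lines with $m(L)>0$ have colour $1$ or $2$.

We apply the localization formula for proper maps [Br, §4]. If $L=L_j$, then $L\cap E_2$ has weight $\bar\xi=z_1z_2/\xi_L$. So this active slot contributes
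$$\frac{\bar\xi+\tau}{\bar\xi\,\tau}=\frac{\Omega}{z_1z_2\tau}\cdot\frac{\xi_L}{\sigma_L}.$$
Each edge from $L$ to a boundary point contributes $\sigma_L$. Each boundary point other than $o$ contributes $1/\Omega$. Each fresh slot contributes $1/(z_1z_2)$, and each empty slot contributes $1/\tau$.

Let $H'$ be $H$ with its boundary points deleted. Comparing with (11), we obtain
$$(z_1z_2)^\chi\tau^\rho F=\Omega^{\rho+\chi-\beta+1}\sum_\kappa\frac{\prod_{\text{edges }pL\text{ of }H'}[pL]}{\prod_{u\in H'}\Delta_{\kappa(u)}}\prod_L\sigma_L^{a(L)}\xi_L^{m(L)},$$
where the sum is over colourings of $H'$ in which no line with $m(L)>0$ has colour $3$.

For a nonexceptional line, this restriction can be dropped, because $a(L)>0$ and $\sigma_L$ vanishes at colour $3$. An exceptional line is isolated in $H'$. If it has $m$ marks, it contributes
$$\frac{z_1^m}{\Delta_1}+\frac{z_2^m}{\Delta_2}=\frac{\tau h_{m-1}(z_1,z_2)+z_1z_2\,h_{m-2}(z_1,z_2)}{\Omega}.$$
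The rest of the sum is $\Psi(W(D))$. This proves (13), and hence Theorem B. ∎

## 9. Proofs of Theorem 1 and Corollary 2

A partition $\lambda$ does not contain $(4,3,2,1)$ exactly when
$$\lambda_4=0,\qquad\text{or}\qquad\lambda_3\le1,\qquad\text{or}\qquad\lambda_2\le2,\qquad\text{or}\qquad\lambda_1\le3.$$
The first two cases are Theorems A and B. The last two are their transposes. Duality of flags gives
$$c_\lambda(v,w,k)=c_{\lambda'}(w_0vw_0,w_0ww_0,n-k),$$
which proves Theorem 1. ∎

For Corollary 2, let $v,w$ again be arbitrary. If $k\le3$, Theorem A applies directly. If $k=4$, then
$$s_\lambda=(x_1x_2x_3x_4)^{\lambda_4}\,s_{(\lambda_1-\lambda_4,\lambda_2-\lambda_4,\lambda_3-\lambda_4)} .$$
Sottile's Pieri rule [So] states that $x_1\cdots x_k\,\mathfrak S_v=\sum\mathfrak S_{v'}$. The sum is over the distinct endpoints $v'$ of saturated $k$-Bruhat chains of length $k$ from $v$ that use each position $1,\dots,k$ once. Apply this rule $\lambda_4$ times, and then apply Theorem A.

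For general $k$, we use three results of Bergeron and Sottile [BS].

* The coefficient $c_\lambda$ vanishes unless $v\le_kw$.
* We have $v\le_kw$ exactly when $v(i)\le w(i)$ for $i\le k$, $v(i)\ge w(i)$ for $i>k$, and every noninversion of $v$ at two positions on the same side of $k$ is also a noninversion of $w$.
* For $v\le_kw$, the coefficient depends only on $\lambda$ and on the permutation obtained from $wv^{-1}$ by deleting its fixed points and standardizing.

The criterion is preserved by deleting a position where $v$ and $w$ agree and standardizing, with $k$ decreased by one if that position is at most $k$. So we may delete all such positions without changing $c_\lambda$. We are left with $k\le4$ or $n-k\le4$, and the second case follows from the first by duality. ∎
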